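# Two-term Weyl laws for the Stokes operator and the buckling problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the second term in Weyl's law for the no-slip Stokes operator and for the buckling problem of a clamped plate, in every dimension. For Riesz means of any positive order the result holds on every bounded Lipschitz domain. For the counting function it holds on smooth domains under Ivrii's non-periodicity hypothesis, and on many domains with corners. This proves a conjecture of Buoso, Luzzini, Provenzano and Stubbe, unconditionally for Riesz means and under non-periodicity for the counting function.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected Lipschitz domain, and put $n=d-1$. Let $\lambda_j^D$ be the eigenvalues of the Dirichlet Laplacian. Let $\lambda_j^S$ and $\lambda_j^B$ be those of the Stokes and buckling problems
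$$-\Delta u+\nabla p=\lambda u,\quad \operatorname{div}u=0,\quad u\in H^1_0(\Omega)^d;\qquad\quad \Delta^2\psi=-\lambda\Delta\psi,\quad \psi\in H^2_0(\Omega).$$
The $\lambda_j^B$ are also the nonzero eigenvalues of the Krein–von Neumann Laplacian [1]. Write $N_D(k),N_S(k),N_B(k)$ for the numbers of eigenvalues below $k^2$, and set
$$L_{\gamma,d}=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)},\qquad \beta_d=\frac{\Gamma(d/2)}{2\sqrt\pi\,\Gamma((d+1)/2)}.$$

### Previous results

**Dirichlet Laplacian.** On smooth domains
$$N_D(k)=L_{0,d}|\Omega|k^d+O(k^n)\tag{1}$$
(Seeley, Pham The Lai; see [13]). If periodic billiard trajectories have measure zero, Ivrii [7] proved
$$N_D(k)=L_{0,d}|\Omega|k^d-\tfrac14L_{0,n}|\partial\Omega|k^n+o(k^n).\tag{2}$$
Piecewise smooth boundaries are treated in [8, 15]. Frank and Larson [4] proved, for every bounded Lipschitz domain and every $\gamma>0$, that
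$$\sum_j(\lambda-\lambda_j^D)_+^\gamma=L_{\gamma,d}|\Omega|\lambda^{\gamma+d/2}-\tfrac14L_{\gamma,n}|\partial\Omega|\lambda^{\gamma+n/2}+o(\lambda^{\gamma+n/2}).\tag{3}$$

**Stokes.** The leading term is due to Métivier [11]. Kozhevnikov [9] obtained the remainder $O(k^n)$ on smooth domains. A two-term heat expansion for smooth domains is stated in [10], but its boundary coefficient is incorrect, as the disc shows (see below).

**Buckling.** On Lipschitz domains the known remainder is $O(k^{d-1/2})$, from work of Kozlov (see [1]). Buoso, Luzzini, Provenzano and Stubbe [2] note that no two-term expansion is known. They conjecture formula (4) below for smooth domains with $\gamma=0$, record its $\gamma=1$ form, and prove it for balls. I know of no later proof.

### New results

**Theorem A.** For every bounded Lipschitz domain and every $\gamma>0$, as $\lambda\to\infty$,
$$\sum_j(\lambda-\lambda_j^B)_+^\gamma=L_{\gamma,d}|\Omega|\lambda^{\gamma+d/2}-\big(\tfrac14+\beta_d\big)L_{\gamma,n}|\partial\Omega|\lambda^{\gamma+n/2}+o(\lambda^{\gamma+n/2}),\tag{4}$$
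$$\sum_j(\lambda-\lambda_j^S)_+^\gamma=nL_{\gamma,d}|\Omega|\lambda^{\gamma+d/2}-\big(\tfrac n4+\beta_d\big)L_{\gamma,n}|\partial\Omega|\lambda^{\gamma+n/2}+o(\lambda^{\gamma+n/2}).\tag{5}$$

Call $\Omega$ *piecewise $C^2$* if there are a closed set $\Sigma\subset\partial\Omega$, possibly empty, and $C_0\ge1$ such that for all small $r$:

- the $r$-neighbourhood of $\Sigma$ in $\mathbb R^d$ has volume at most $C_0r^2$;
- if $x_0\in\partial\Omega$ and $\operatorname{dist}(x_0,\Sigma)\ge C_0r$, then in $B(x_0,r)$ the domain is one side of a $C^2$ graph with second derivatives bounded by $C_0$.

Call such a domain *non-periodic* if almost every billiard trajectory has infinitely many reflections, all transversal and outside $\Sigma$, and is not periodic. For smooth domains and polyhedra only the last requirement is a restriction.

**Theorem B.** Let $\Omega$ be piecewise $C^2$.

(a) If (1) holds, then $N_B=N_D+O(k^n)$ and $N_S=nN_D+O(k^n)$.

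(b) If $\Omega$ is non-periodic and (2) holds, then
$$N_B(k)=L_{0,d}|\Omega|k^d-\big(\tfrac14+\beta_d\big)L_{0,n}|\partial\Omega|k^n+o(k^n),$$
$$N_S(k)=nL_{0,d}|\Omega|k^d-\big(\tfrac n4+\beta_d\big)L_{0,n}|\partial\Omega|k^n+o(k^n).$$

By Ivrii's theorem, (b) applies to every smooth non-periodic domain, including all convex analytic domains [13]. It also applies to polygons and rectangular boxes. In dimension three it gives
$$N_S(k)=\frac{|\Omega|}{3\pi^2}k^3-\frac{3|\partial\Omega|}{16\pi}k^2+o(k^2).$$
We do not remove non-periodicity for the counting function. That is open even for the Dirichlet Laplacian.

As a check, the Stokes frequencies of the unit disc are the positive zeros of the Bessel functions $J_{|l|+1}$, $l\in\mathbb Z$. So $N_D-N_S$ counts the zeros of $J_0$ and $J_1$, and equals $2k/\pi+O(1)$. This agrees with $\beta_2=1/\pi$. The formula in [10] omits $\beta_d$.

### Method

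The guiding idea comes from Chaves-Silva and Sun [3] and the companion paper [14]. They study the stationary Stokes system at frequency $1/h$. There the pressure is harmonic and acts only at the boundary, so energy still follows billiard rays. They use this to prove stabilization.

We use it to count eigenvalues. The deviation from the Dirichlet count is the index of a form on harmonic pressures. Up to a subspace of small dimension, these pressures live in a layer of width $h$. We follow the layer's wave packets along billiard rays. When a ray does not return, only its local phase shift contributes to the index.

We also use an index identity in the spirit of Friedlander [5], Krein's trace-of-logarithm formula, a Morawetz multiplier, and Gaussian beams.

## 2. Reduction to harmonic pressures

Let $A$ be the Dirichlet Laplacian, acting componentwise on vector fields. Put
$$P=h^2A,\quad R(z)=(P-z)^{-1},\quad D(x)=\operatorname{dist}(x,\partial\Omega),\quad t=D/h.$$
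The inner normal is $\mathbf n$, and $\operatorname{ind}$ denotes the number of negative eigenvalues. Unlabelled norms are $L^2$ norms. Constants are independent of $h\to0$.

We use these standard facts on Lipschitz domains [6, 12].

- *Hardy:* $\|u/D\|\le C\|\nabla u\|$ on $H^1_0$, and $\|\psi/D^2\|+\|\nabla\psi/D\|\le C\|\Delta\psi\|$ on $H^2_0$.
- *Nečas:* $\|p\|\le C\|\nabla p\|_{H^{-1}}$ if $\int p=0$.
- *Rellich:* if $v\in\operatorname{Dom}A$, then $\partial_{\mathbf n}v\in L^2(\partial\Omega)$. For a smooth real field $\mathbf a$ and $Q=2\mathbf a\cdot h\nabla+h\operatorname{div}\mathbf a$,
$$\operatorname{Re}\langle Pv,Qv\rangle=2h^3\operatorname{Re}\sum_{i,j}\int\partial_ia_j\,\partial_iv\,\partial_j\bar v-\frac{h^3}2\int\Delta(\operatorname{div}\mathbf a)|v|^2+h\int_{\partial\Omega}\mathbf a\cdot\mathbf n\,|h\partial_{\mathbf n}v|^2.\tag{6}$$

For real Lipschitz $\theta$ and $u\in H_0^1$ we also have
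$$\|h\nabla(\theta u)\|^2=\operatorname{Re}\langle Pu,\theta^2u\rangle+\|(h\nabla\theta)u\|^2.\tag{7}$$

We treat two cases $m=0,1$ together. Define
$$Z_0=N_D-N_B,\qquad Z_1=dN_D-N_S-N_B.$$
Then $N_S=nN_D+Z_0-Z_1$. Our goal is $Z_m(k)\sim K_mk^n$ in the appropriate sense, where
$$K_m=(m+1)\beta_dL_{0,n}|\partial\Omega|.$$

Let $\Pi$ be the orthogonal projection onto the harmonic functions in $L^2(\Omega)$, and $\Pi_0$ the projection onto those of mean zero. By Nečas' inequality, the bounded operator
$$S=1-\Pi_0-\Pi_0\operatorname{div}A^{-1}\nabla\Pi_0$$
is positive and invertible. Put
$$\begin{aligned}m=0:&\quad E=\Pi,&&f(z)=zR(z),\\ m=1:&\quad E=P^{-1}h\nabla\Pi_0S^{-1/2},&&f(z)=zPR(z)=z+z^2R(z).\end{aligned}$$
In both cases $\operatorname{Im}f(z)>0$ when $\operatorname{Im}z>0$, and $Ep$ is biharmonic. For $m=1$ we have $\|h\nabla Ep\|=\|\Pi_0p\|$. Hardy's inequality therefore gives, in both cases,
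$$\|t^{-m}Ep\|\le C\|p\|.\tag{8}$$

**Lemma 1.** If $z>0$ and $z/h^2$ is not an eigenvalue of any of the three problems, then
$$Z_m(\sqrt z/h)=\operatorname{ind}\big(1+E^*f(z)E\big).$$

*Proof.* Let $G=1-zP^{-1}$, and let $\mathcal H$ be a closed subspace. Suppose that $G$ and its compression to $\mathcal H^\perp$ are invertible. Then the compression of $G^{-1}$ to $\mathcal H$ is the inverse of the Schur complement. Hence
$$\operatorname{ind}G=\operatorname{ind}(G|_{\mathcal H^\perp})+\operatorname{ind}(G^{-1}|_{\mathcal H}).$$

For $m=0$, work in $L^2$ with $\mathcal H=\operatorname{Ran}\Pi$. Then $\mathcal H^\perp=\Delta H^2_0$, and $\langle G\Delta\psi,\Delta\psi\rangle=\|\Delta\psi\|^2-zh^{-2}\|\nabla\psi\|^2$. This form has index $N_B$. Also $G^{-1}=1+f(z)$.

For $m=1$, work in $(H^1_0)^d$ with norm $\|h\nabla u\|$, and take $\mathcal H=\operatorname{Ran}E$. A field $u$ lies in $\mathcal H^\perp$ exactly when $\operatorname{div}u\in\Delta H_0^2$. So
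$$\mathcal H^\perp=\{\operatorname{div}u=0\}\oplus\nabla H^2_0,$$
which is the Crouzeix–Velte splitting. The summands are orthogonal in both $L^2$ and $H^1_0$, and $G$ has indices $N_S$ and $N_B$ on them. The form of $G^{-1}$ is $\|h\nabla v\|^2+\langle f(z)v,v\rangle$. ∎

## 3. A finite-rank model

Take a Whitney decomposition of $\Omega$ in which the doubled cubes have bounded overlap and $D$ is comparable to the side length on each of them. There are $O(\ell^{-n})$ cubes of side $\ell$.

Split a Whitney cube $\mathcal Q$ into $j^d$ equal cubes. Suppose a biharmonic $v$ is orthogonal, on each of them, to the polynomials of degree less than $N$. This is $C_Nj^d$ linear conditions. Poincaré's inequality and interior estimates give
$$\|v\|_{L^2(\mathcal Q)}\le C_Nj^{-N}\|v\|_{L^2(2\mathcal Q)}.\tag{9}$$

**Lemma 2.** For $a>0$ and $\ell_0>0$ there is a subspace of codimension at most $C_a\ell_0^{-n}$ on which $\|(1+D/\ell_0)^at^{-m}Ep\|\le C_a\|p\|$.

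*Proof.* On each cube of side $\ell>\ell_0$, use (9) with $j=\lceil(\ell/\ell_0)^{1/(2d)}\rceil$ and $N\ge2da$. The number of conditions is at most $C\sum\ell^{-n}(\ell/\ell_0)^{1/2}\le C\ell_0^{-n}$, the sum being over dyadic $\ell>\ell_0$. Now sum over the cubes and use (8). ∎

We distinguish two regimes.

- In the *coarse regime*, used for Theorem A, $\Omega$ is Lipschitz and $U=\emptyset$.
- In the *fine regime*, used for Theorem B, $\Omega$ is piecewise $C^2$, $r=h^{2/3}$, and $U=\{x:\operatorname{dist}(x,\Sigma)<6C_0r\}$.

Fix $s\ge d+2$ and let $w=t^{m-1}(1+t)^{-s}$. For real $z$ outside the spectrum of $P$, the operator $wf(z)w$ is bounded, by Hardy's inequality. Let $\nu(z,b)$ be the dimension of its spectral subspace for $\mathbb R\setminus[-b,b]$.

For $0<\varepsilon<1$ choose $\chi\in C_c^\infty(0,\infty)$ with $0\le\chi\le1$ and $\chi=1$ on $[\varepsilon,1/\varepsilon]$. Choose $\tau>0$ with $\tau\sup_{\operatorname{supp}\chi}w^{-1}\le\varepsilon$. For $c>0$ define
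$$\chi_h=\chi(t)\min\{1,\operatorname{dist}(x,U)/h\},\qquad T=\chi_hEE^*\chi_h,$$
$$Y=(T-\tau^2)_+^{1/2},\qquad M_c(z)=c+Yf(z)Y.$$
The support of $\chi_h$ meets $O(h^{-n})$ Whitney cubes. By (9), $\|\chi_hEp\|\le\tau\|p\|$ on a subspace of codimension $O(h^{-n})$. Also, each $u\in\operatorname{Ran}Y$ equals $\chi_hEp$ with $\|p\|\le\|u\|/\tau$. Using interior estimates, we get
$$\operatorname{rank}Y\le C_\varepsilon h^{-n},\qquad \|h\nabla u\|\le C_\varepsilon\|u\|\quad(u\in\operatorname{Ran}Y).\tag{10}$$

**Proposition 3.** Fix $b\ge1$ and $0<\delta\le1/2$. For every sufficiently small $\varepsilon$, all small $h$, and all $z$ as in Lemma 1,
$$\operatorname{ind}M_{1+\delta}(z)-\mathrm{Err}\le Z_m(\sqrt z/h)\le\operatorname{ind}M_{1-\delta}(z)+\mathrm{Err},$$
where $\mathrm{Err}=\delta h^{-n}+2\nu(z,b)$.

*Proof.* Apply Lemma 2 with $a=s+2$ and $\ell_0$ a large multiple of $h$. On a subspace of codimension at most $\delta h^{-n}/2$ we get
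$$\|w^{-1}Ep\|\le C_\delta\|p\|,\qquad\|w^{-1}(1-\chi(t))Ep\|\le C_\delta\varepsilon\|p\|.$$
The support of $\chi(t)-\chi_h$ meets $O(r^2h^{-d})=o(h^{-n})$ Whitney cubes. By (9), $o(h^{-n})$ further conditions give $\|w^{-1}(\chi(t)-\chi_h)Ep\|\le\varepsilon\|p\|$.

Write the polar decomposition as $\chi_hE=T^{1/2}V$, and put $E_1=YV$. The operator $\chi_hE-E_1$ has norm at most $\tau$, and its range is supported in $\operatorname{supp}\chi_h$. Thus on our subspace
$$\|w^{-1}(E-E_1)p\|\le(C_\delta+2)\varepsilon\|p\|.$$

Finally, require $w^{-1}Ep$ and $w^{-1}E_1p$ to be orthogonal to the spectral subspace defining $\nu(z,b)$. For small $\varepsilon$, the forms of $E^*fE$ and $E_1^*fE_1$ then differ by at most $\delta\|p\|^2$, on a subspace of codimension at most $\mathrm{Err}$. The operators $E_1^*fE_1$ and $YfY$ have the same nonzero eigenvalues, which finishes the proof. ∎

## 4. The Dirichlet resolvent near the boundary

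This section bounds $\nu$.

**Lemma 4.** Let $O\subset\mathbb R^d$ be bounded, let $O^+$ be its open $h$-neighbourhood, and let $\Lambda\ge1$, $N\in\mathbb N$. On a subspace of $\operatorname{Ran}1_{P\le4}$ of codimension at most $C_N|O^+|(\Lambda/h)^d$,
$$\|(1+t^{-1})u\|_{L^2(O\cap\Omega)}\le C_N\Lambda^{-N}\|u\|.$$

*Proof.* Choose cutoffs $\theta_0,\dots,\theta_{N+1}$ supported in $O^+$, with $\theta_0=1$ on $O$, $\theta_{j+1}=1$ on $\operatorname{supp}\theta_j$, and $|h\nabla\theta_j|\le C_N$. Put $u_i=P^iu$.

For $i,j\le N$, require $\theta_ju_i$ to be orthogonal to the Dirichlet eigenfunctions of $O^+$ with eigenvalue at most $(\Lambda/h)^2$. By the Berezin–Li–Yau inequality there are at most $C|O^+|(\Lambda/h)^d$ of these. By (7),
$$\Lambda^2\|\theta_ju_i\|^2\le\|h\nabla(\theta_ju_i)\|^2\le C_N\big(\|\theta_{j+1}u_i\|^2+\|\theta_{j+1}u_{i+1}\|^2\big).$$
Iterate, use $\|u_i\|\le4^i\|u\|$, and apply Hardy's inequality to $\theta_0u$. ∎

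**Lemma 5.** On any Lipschitz domain there is $b_0$ such that, for $b\ge b_0$ and $y\ge0$,
$$\int_0^2\big(h^n\nu(z,b)-2y\big)_+dz\le Cb^{-1}(1+y)^{1-2s/(d+1)}.$$

*Proof.* Hardy's inequality gives $\|w(P+1)^{-1/2}\|\le C$. Put $G=1_{P\le4}w$. Then $\|G\|\le C$, and for $0\le z\le2$,
$$wf(z)w=z^{m+1}G^*R(z)G+O(1).$$
Apply Lemma 4 to $O=\{x\in\Omega:t<\Lambda\}$. Here $|O^+|\le C\Lambda h$, and $w\le\Lambda^{-s}$ outside $O$. So the $j$-th singular value of $G$ is at most $C(1+jh^n)^{-s/(d+1)}$. Hence $G=G_1+G_2$, with both ranges in $\operatorname{Ran}1_{P\le4}$ and
$$\operatorname{rank}G_1\le yh^{-n},\qquad\|G_2\|_{HS}^2\le Ch^{-n}(1+y)^{1-2s/(d+1)}.$$
For large $b$, the quantity $\nu(z,b)-2yh^{-n}$ is at most the number of eigenvalues of $G_2^*R(z)G_2$ outside $[-b/8,b/8]$.

By the Birman–Schwinger principle, for almost every $z$ this number is the difference of the counting functions of $P-8G_2G_2^*/b$ and $P+8G_2G_2^*/b$. Its integral over $\mathbb R$ is the difference of their traces on $\operatorname{Ran}1_{P\le4}$, namely $16\|G_2\|_{HS}^2/b$. ∎

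For the rest of this section we are in the fine regime. Put
$$\Gamma=\{x\in\partial\Omega:\operatorname{dist}(x,\Sigma)\ge5C_0r\},\qquad\omega=(1+\operatorname{dist}(x,\Gamma)/h)^{-s}.$$
Then $|h\nabla\omega|\le s\omega$, and
$$\omega=(1+t)^{-s}\quad\text{on }\{D\le r\}\setminus U.\tag{11}$$
On $H^1_0$ let $\|u\|_+^2=\|\omega u\|^2+\|\omega h\nabla u\|^2$. Let $\|\cdot\|_-$ be the dual norm.

**Lemma 6.** Fix $\zeta\notin\mathbb R$. Uniformly for $z\in[1/2,2]+h\zeta$, we have $\|R(z)g\|_+\le C\|g\|_-$.

*Proof.* First let $g\in L^2$. Put $u=R(z)g$, $\mathfrak e=|u|^2+|h\nabla u|^2$, and
$$\mathcal D(B)=\int_{B\cap\Omega}\big(h\mathfrak e+|g|\mathfrak e^{1/2}\big)+h\int_{B\cap\partial\Omega}|h\partial_{\mathbf n}u|^2.$$

*Global bound.* The real and imaginary parts of $\langle g,u\rangle$ give $h\int\mathfrak e\le C\int|g||u|$. The operator $Q$ in (6) is skew-symmetric, so $|\operatorname{Re}\langle zv,Qv\rangle|\le Ch\|v\|\|Qv\|$. Using (6) with a field satisfying $\mathbf a\cdot\mathbf n\ge1$, we obtain
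$$\mathcal D(\mathbb R^d)\le C\int|g|\mathfrak e^{1/2}\le C\|\omega^{-1}g\|\,\|u\|_+.\tag{12}$$

*Local bound.* Let $x_0\in\Gamma$ and $B_j=B(x_0,(j+2)r)$ for $0\le j\le3$. Since $r^2=o(h)$, there is a Cartesian coordinate $y$ with $y>0$ on $\Omega\cap B_3$ and $y\le h$ on $\partial\Omega\cap B_3$. Put
$$\varrho=1+y/h,\qquad\mathcal E_j=\int_{B_j\cap\Omega}\varrho^{-2s}\mathfrak e.$$
For $j\le2$, let $\theta$ be a cutoff at scale $r$, equal to $1$ on $B_j$ and supported in $B_{j+1}$. Apply (6) to $v=\theta u$, with $q=2s-2$ and $\mathbf a=-\varrho^{1-q}\nabla y/(q-1)$. The two volume terms are
$$2\int\varrho^{-q}|h\partial_yv|^2-\frac{q(q+1)}2\int\varrho^{-q-2}|v|^2.$$
The zero extension of $v$ vanishes at $y=0$. So the one-dimensional Hardy inequality gives
$$\int\varrho^{-q}|h\partial_yv|^2\ge\frac{(q+1)^2}4\int\varrho^{-q-2}|v|^2.$$
The volume terms therefore dominate a positive multiple of $\|H\|^2$, where $H=\varrho^{1-s}|h\partial_yv|+\varrho^{-s}|v|$.

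We have $|Qv|\le C\varrho^{2-s}H$ and $|[P,\theta]u|\le Ch^{1/3}\mathfrak e^{1/2}$. By Cauchy–Schwarz,
$$\|H\|^2\le C\mathcal D(B_3)+Ch^{2/3}\int_{B_{j+1}\cap\Omega}\varrho^{4-2s}\mathfrak e.$$
Considering $\varrho\le h^{-1/12}$ and $\varrho>h^{-1/12}$ separately shows that $h^{2/3}\varrho^{4-2s}\le h^{1/3}\varrho^{-2s}+h$. We recover the full gradient from (7), applied with $\theta\varrho^{-s}$. This gives
$$\mathcal E_j\le C\mathcal D(B_3)+Ch^{1/3}\mathcal E_{j+1}.$$
Since $h\mathcal E_3\le\mathcal D(B_3)$, three steps give $\mathcal E_0\le C\mathcal D(B_3)$.

*Summation.* Let $x_0$ run over a maximal $r$-separated subset of $\Gamma$. If $\operatorname{dist}(x,\Gamma)<r$, then $x$ and its nearest point of $\Gamma$ lie in one of the balls $B_0$, and for that ball $\omega(x)\le C\varrho(x)^{-s}$. Elsewhere $\omega^2\le h$. Thus $\|u\|_+^2\le C\mathcal D(\mathbb R^d)$, and (12) yields $\|u\|_+\le C\|\omega^{-1}g\|$.

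The dual of this estimate at $\bar z$ is $\|\omega R(z)g\|\le C\|g\|_-$. Finally, (7) with $\theta=\omega$ gives $\|u\|_+\le C(\|\omega u\|+\|g\|_-)$. ∎

**Lemma 7.** For $0<\sigma\le1$, uniformly for $z\in[1/2,2]$ outside the spectrum of $P$,
$$\nu(z,C/\sigma)\le\operatorname{rank}1_{|P-z|<\sigma h}+o(h^{-n}).$$

*Proof.* Let $R^\flat=R(z)1_{|P-z|\ge\sigma h}$. As functions of $P$,
$$|R^\flat-R(z+ih)|\le\frac2\sigma\operatorname{Im}R(z+ih).$$
Lemma 6 and Cauchy–Schwarz give $\|R^\flat g\|_+\le C\sigma^{-1}\|g\|_-$.

Split $w=w_1+w_2$, where $w_1$ is the restriction of $w$ to the set in (11). Hardy's inequality for $\omega u$ gives $\|w_1u\|\le C\|u\|_+$. So $\|w_1R^\flat w_1\|\le C/\sigma$.

Outside $U$ we have $w_2\le h$. Apply Lemma 4 with $O=U$, $\Lambda=h^{-1/(4d)}$ and $N=4d$. It shows that $w_21_{P\le4}$ is $O(h)$ up to rank $O(h^{4/3-d-1/4})=o(h^{-n})$.

Since $\|R^\flat\|\le1/(\sigma h)$, the part $P\le4$ contributes $O(1/\sigma)$ to $w_2R^\flat w+w_1R^\flat w_2$, up to rank $o(h^{-n})$. The part $P>4$ contributes $O(1)$, because $\|w(P+1)^{-1/2}\|\le C$. ∎

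## 5. Boundary wave packets

Cover $\partial\Omega$ by finitely many charts in which, after a rigid motion, $\Omega=\{x_d>\varphi(x')\}$. Call $x_0\in\partial\Omega$ *regular* if $x_0'$ is a Lebesgue point of $\nabla\varphi$ in every chart containing $x_0$. In the fine regime we also require $x_0\notin\Sigma$. Almost every point is regular.

Let $\rho=(x_0,\xi)$, where $x_0$ is regular and $\xi\in\mathbb R^d\setminus\{0\}$ is tangent at $x_0$. Write $d\rho=dS(x_0)\,d\xi$. Put
$$\alpha=\sqrt{1+|\nabla\varphi(x_0')|^2},\qquad q(x')=\varphi(x')-\varphi(x_0')-\nabla\varphi(x_0')\cdot(x'-x_0').$$
For $F=F(X,t)\in L^2(\mathbb R^n\times\mathbb R_+)$ define
$$JF(x)=\frac{e^{i(\xi\cdot(x-x_0)-\xi_dq(x'))/h}}{\alpha^{1/2}h^{n/4+1/2}}\,F\Big(\frac{x'-x_0'}{\sqrt h},\frac{x_d-\varphi(x')}{\alpha h}\Big),$$
multiplied by a fixed cutoff to a small neighbourhood of $x_0$. Then $\|JF\|\to\|F\|$.

In the variables $(X,t)$, the bounded function $\nabla q$ tends to $0$ locally in measure. The ratio $D/h$ is comparable to the second argument $t$, and converges to it locally in measure. Indeed, for most $X$ the mean of $|\nabla q|$ over $B(x',Ch)$ is small. Since $q$ is Lipschitz, its oscillation on that ball is then $o(h)$.

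Let $\mathcal T$ be the Schwartz class on $\mathbb R^n\times[0,\infty)$, and put
$$\nabla_\rho=i\xi+\mathbf n\partial_t,\qquad P_\rho=-\partial_t^2+|\xi|^2.$$
For $F\in\mathcal T$, dominated convergence gives $h\nabla JF-J\nabla_\rho F\to0$ in $L^2$, with any weight $(1+t)^N$. Integrating by parts,
$$\langle h\nabla JF,h\nabla v\rangle-\langle JP_\rho F,v\rangle=o(1)\,\big\|(1+t)^{-N}(|v|+|h\nabla v|)\big\|_{L^2(\operatorname{supp}JF)}.\tag{13}$$
This holds for $v\in H^1_0$. It holds for all $v\in H^1_{\rm loc}$ if $F$ has compact support in $t>0$.

Let $R_\rho(z)$ be the Dirichlet resolvent of $P_\rho$ on $\mathbb R_+$. Define $f_\rho(z)$ from it as in Section 2. For real $z>|\xi|^2$ we take boundary values from the upper half-plane.

A uniformly bounded family $B_h$ *has symbol* $B_\rho$, an operator in the variable $t$, if $\|B_hJF-JB_\rho F\|\to0$ for all $F\in L^2$. It suffices to check this on a dense set. Symbols respect sums and products. By polynomial approximation, they respect continuous functions of self-adjoint families.

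Put
$$e(t)=\sqrt{2|\xi|}\,t^me^{-|\xi|t}\,\mathbf u,$$
where $\mathbf u=1$ for $m=0$, and $\mathbf u$ is the unit vector $(i\xi-|\xi|\mathbf n)/(\sqrt2|\xi|)$ for $m=1$. Put
$$e_\varepsilon=\big(1-\tau^2/\|\chi e\|^2\big)_+^{1/2}\chi e.$$
This function vanishes identically when $|\xi|$ is large.

**Lemma 8.** $Y$ has symbol $Y_\rho=(|e_\varepsilon\rangle\langle e_\varepsilon|)^{1/2}$. For fixed $z\notin\mathbb R$, $R(z)$ has symbol $R_\rho(z)$.

*Proof.* The second statement is (13) applied to $R_\rho(z)F\in\mathcal T$. In the same way, using Hardy's inequality,
$$\|h\nabla(P^{-1}JF-JR_\rho(0)F)\|\to0\qquad(F\in\mathcal T).$$
Multiplication by $\chi_h$ has symbol $\chi$. It follows that the uniformly bounded families
$$\chi_hP^{-1}h\nabla,\qquad h\operatorname{div}P^{-1}\chi_h,\qquad h\operatorname{div}P^{-1}h\nabla$$
have the symbols obtained by substituting $\chi$, $R_\rho(0)$ and $\nabla_\rho$.

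We claim that $\Pi$ has symbol $\pi_\rho$, the projection onto $e^{-|\xi|t}$. Let $F=a(X)e^{-|\xi|t}\in\mathcal T$. Then (13) and Hardy's inequality give
$$\langle JF,h^2\Delta\psi\rangle=o(1)\|h^2\Delta\psi\|\qquad(\psi\in H^2_0).$$
Hence $(1-\Pi)JF\to0$.

Next let $F=P_\rho G$ with $G\in C_c^\infty(\mathbb R^n\times(0,\infty))$. For harmonic $p$, (13) and interior gradient estimates give $\langle JF,p\rangle=o(1)\|p\|$. Hence $\Pi JF\to0$. Such $F$ are dense in $\ker\pi_\rho$, so the claim follows. Since $JF$ tends weakly to $0$, $\Pi_0$ has the same symbol.

Finally, $R_\rho(0)e^{-|\xi|t}=te^{-|\xi|t}/(2|\xi|)$. It follows that $S$ has symbol $1-\pi_\rho/2$, and then that $T$ has symbol $|\chi e\rangle\langle\chi e|$. This gives the symbol of $Y$. ∎

The operator $M_\rho(z)=c+Y_\rho f_\rho(z)Y_\rho$ equals $c$ on $e_\varepsilon^\perp$. On the span of $e_\varepsilon$ it equals
$$\mu(\rho,z)=c+\langle f_\rho(z)e_\varepsilon,e_\varepsilon\rangle.$$
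We take $\arg\mu\in[0,\pi]$. For $\operatorname{Im}z>0$ we have $\mu\ne0$. For real $z>0$ there are two cases.

- If $|\xi|^2>z$, then $f_\rho(z)\ge0$, so $\mu>0$.
- If $\eta^2=z-|\xi|^2>0$ with $\eta>0$, then $\operatorname{Im}\mu=z^{m+1}\eta^{-1}|\int e_\varepsilon\sin\eta t\,dt|^2$. The integral $\int\chi t^me^{-|\xi|t}\sin\eta t\,dt$ is analytic in $|\xi|\in(0,\sqrt z)$ and positive near $\sqrt z$. So $\mu\ne0$ for almost every $\rho$.

We now compute the phase shift. Let $\kappa=\sqrt{|\xi|^2-z}$, with $\operatorname{Re}\kappa>0$ for $\operatorname{Im}z>0$. Then $R_\rho(z)e^{-|\xi|t}=(e^{-\kappa t}-e^{-|\xi|t})/z$, which gives
$$1+\langle f_\rho(z)e,e\rangle=\Big(\frac{2|\xi|}{|\xi|+\kappa}\Big)^{m+1}.\tag{14}$$
For $m=1$, note that the left side equals $\langle R_\rho(z)P_\rho e,P_\rho e\rangle$, and that $P_\rho e=(2|\xi|)^{3/2}e^{-|\xi|t}\mathbf u$.

For real $z>|\xi|^2$ we have $\kappa=-i\eta$, so (14) has argument $(m+1)\arccos(|\xi|/\sqrt z)$. Define
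$$I_{c,\varepsilon}(z)=\frac1{\pi(2\pi)^n}\int\arg\mu(\rho,z)\,d\rho.$$
As $\varepsilon\to0$, $e_\varepsilon\to e$ in $L^1\cap L^2$. Also $\pi^{-1}\int_{|\xi|<1}\arccos|\xi|\,d\xi=\beta_d(2\pi)^nL_{0,n}$. By dominated convergence,
$$\lim_{c\to1}\lim_{\varepsilon\to0}I_{c,\varepsilon}(z)=K_mz^{n/2},\qquad0\le I_{c,\varepsilon}(z)\le Cz^{n/2}\qquad(z>0).\tag{15}$$

## 6. Propagation along billiard rays

Fix $\zeta$ with $\operatorname{Im}\zeta>0$. In the coarse regime put $z_h=z_0=\zeta$. In the fine regime put $z_h=1+h\zeta$ and $z_0=1$, and assume that $\Omega$ is non-periodic.

**Lemma 9.** The family $M=M_c(z_h)$ is uniformly bounded. For almost every $\rho$, every $F$ and every $l\in\mathbb N$,
$$\langle M^lJF,JF\rangle\to\langle M_\rho(z_0)^lF,F\rangle.$$

*Proof.* In the coarse regime this follows from Lemma 8.

In the fine regime, take $\tilde\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $\operatorname{supp}\chi$. Put $\tilde\chi_h=\tilde\chi(t)1_{\Omega\setminus U}$ and $\mathcal R=\tilde\chi_hR(z_h)\tilde\chi_h$. Then $YR(z_h)Y=Y\mathcal RY$. By (11) and Lemma 6, $\mathcal R$ is uniformly bounded.

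If $|\xi|>1$, then $R_\rho(1)$ preserves $\mathcal T$. By (13) and Lemma 6, $\mathcal R$ has symbol $\tilde\chi R_\rho(1)\tilde\chi$, and we are done.

Let $|\xi|<1$. Follow the ray leaving $x_0$ in the direction $\xi+\sqrt{1-|\xi|^2}\,\mathbf n$. Let $\rho_j=(x_j,\xi_j)$ be its successive reflections, with $\rho_0=\rho$, and let $J_j$ be the corresponding packet maps. We use the same chart at equal points. Put $\eta_j=\sqrt{1-|\xi_j|^2}$ and $\ell_j=|x_{j+1}-x_j|$.

The billiard map preserves $d\rho$. By hypothesis and Poincaré recurrence, almost every $\rho$ satisfies
$$x_j\notin\Sigma,\quad0<|\xi_j|<1,\quad\rho_j\ne\rho_0\ (j\ge1),\quad\sum\ell_j=\infty,\quad\limsup\eta_j>0.\tag{16}$$

Consider finite sums of terms $c(h)J_jF$ with $j\ge1$ and $c(h)$ bounded. Let $\mathcal S$ be their closure for the seminorm $\limsup_{h\to0}\|\cdot\|$. Every element of $\mathcal S$ is asymptotically orthogonal to every $J_0F$. This follows from concentration if $x_j\neq x_0$, and from the Riemann–Lebesgue lemma if $x_j=x_0$. We claim that
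$$\mathcal RJ_0F-J_0\big(\tilde\chi R_\rho(1)\tilde\chi F\big)\in\mathcal S.\tag{17}$$
The same proof applies starting from each $\rho_j$. With Lemma 8, this gives $M\mathcal S\subset\mathcal S$ and $MJ_0F-J_0M_\rho(1)F\in\mathcal S$. The lemma then follows by induction on $l$.

To prove (17) we may take $F\in\mathcal T$. The outgoing solution has the form
$$R_\rho(1)\tilde\chi F=G_0+b_0(X)e^{i\eta_0t},$$
where $b_0$ is Schwartz and $G_0\in\mathcal T$ vanishes for large $t$. We continue the second term by beams.

*Beams.* The $j$-th segment has direction $v_j=\xi_j+\eta_j\mathbf n_j=\xi_{j+1}-\eta_{j+1}\mathbf n_{j+1}$. Write $x=x_j+\lambda v_j+y$ with $y\perp v_j$. For a Schwartz function $a_j$ on $v_j^\perp$ put
$$W_j=h^{-n/4-1/2}e^{i\lambda/h}\big(e^{i\lambda(\zeta+\Delta)/2}a_j\big)(y/\sqrt h).$$
Cut $W_j$ off to a thin fixed tube around the slightly extended segment. By transversality, the ends of the tube lie outside $\overline\Omega$. In $(-h^2\Delta-z_h)W_j$ the terms of relative order $1$ and $h$ cancel, so
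$$\|(-h^2\Delta-z_h)W_j\|_{L^2(\Omega)}=O(h^{3/2}).$$

*Matching.* Near $x_j$, use the variables $(X,t)$ of $J_j$, with $t$ bounded. There $\lambda/h$ is the phase of $J_j$, plus $\eta_jt$, plus a constant multiple of $q(x')/h$. The last term converges to a real quadratic form in $X$, because the boundary is $C^2$.

Moreover $y/\sqrt h\to LX$, where $L$ is linear with $|\det L|=\alpha\eta_j$. Transversality gives $|y|/\sqrt h\ge C^{-1}|X|-C$, so dominated convergence applies. The same reasoning works at $x_{j+1}$. We obtain
$$W_j=J_j(b_je^{i\eta_jt})+o(1)\ \text{ near }x_j,$$
$$W_j=-e^{i\ell_j/h}J_{j+1}(b_{j+1}e^{-i\eta_{j+1}t})+o(1)\ \text{ near }x_{j+1}.$$
These hold on layers $t\le C$, in the norm $\|\cdot\|+\|h\nabla\cdot\|$.

The map $a_j\mapsto b_j$ is a bijection of Schwartz spaces. Starting from $b_0$, the first relation therefore defines $a_j$, and the second defines $b_{j+1}$. The Jacobians give
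$$\eta_j\|b_j\|^2=\|a_j\|^2,\qquad\eta_{j+1}\|b_{j+1}\|^2=e^{-\ell_j\operatorname{Im}\zeta}\|a_j\|^2.$$
By (16), $\liminf_N\|b_N\|=0$.

*Conclusion.* Let $c_j=e^{i(\ell_0+\dots+\ell_{j-1})/h}$. Fix $\psi\in C_c^\infty([0,1))$ with $\psi(0)=1$, and put
$$u=J_0G_0+\sum_{j<N}c_jW_j+c_NJ_N(b_N\psi(t)).$$
At every $x_j$ the profiles cancel at $t=0$. Subtract the matching errors, cut off to the layers. This changes $u$ by $o(1)$ in the above norm and makes $u\in H^1_0$. By (13),
$$(P-z_h)u=\tilde\chi_hJ_0F+g+O_{L^2}(h^{3/2}),\qquad\limsup_{h\to0}\|g\|_-\le C\|b_N\|,$$
with $C$ independent of $N$. Lemma 6 and $\|R(z_h)\|\le C/h$ give
$$\limsup_{h\to0}\|\mathcal RJ_0F-\tilde\chi_hu\|\le C\|b_N\|.$$
The matching relations show that $\tilde\chi_hu-J_0(\tilde\chi R_\rho(1)\tilde\chi F)\in\mathcal S$. Letting $N\to\infty$ along a suitable subsequence proves (17). ∎

## 7. The index of the model

**Proposition 10.** In the setting of Section 6, as functions of real $\zeta$,
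$$h^n\operatorname{ind}M_c(z_h)\to I_{c,\varepsilon}(z_0)\quad\text{weak-}*\text{ in }L^\infty(\mathbb R).$$

*Proof.* For $\operatorname{Im}\zeta>0$ put $\Xi=\pi^{-1}\operatorname{Im}\log M$. On the finite-dimensional space $\operatorname{Ran}Y$ we have $\operatorname{Im}M>0$. On its complement, $M=c$ and $\Xi=0$.

So $\operatorname{tr}\Xi$ is $\pi^{-1}$ times the sum of the arguments of the eigenvalues of $M$. It is harmonic in $\zeta$ and bounded by $\operatorname{rank}Y$. Its boundary values are $\operatorname{ind}M$ almost everywhere. Poisson kernels span a dense subspace of $L^1(\mathbb R)$. By (10), it therefore suffices to show
$$h^n\operatorname{tr}\Xi\to I_{c,\varepsilon}(z_0)\qquad(\operatorname{Im}\zeta>0).\tag{18}$$

*Diagonal matrix elements.* For any $g$, the Herglotz theorem gives a positive measure $\mathfrak m_g$ of mass $\|g\|^2$ with
$$\langle(M-\lambda)^{-1}g,g\rangle=\int\frac{d\mathfrak m_g(x)}{x-\lambda}\qquad(\operatorname{Im}\lambda<0).$$
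Since $\operatorname{Im}\log M=-\int_{-\infty}^0\operatorname{Im}(M-x)^{-1}dx$, Stieltjes inversion gives $\langle\Xi g,g\rangle=\mathfrak m_g((-\infty,0))$. In particular $0\le\Xi\le1$.

Take $g=JF$. By Lemma 9 the transforms converge to $\langle(M_\rho(z_0)-\lambda)^{-1}F,F\rangle$ for large $|\lambda|$. By Vitali's theorem they converge on the whole lower half-plane. So the measures converge weakly, with no loss of mass. For almost every $\rho$ the limit has no atom at $0$, because $\mu\ne0$. Hence
$$\langle\Xi JF,JF\rangle\to\pi^{-1}\arg\mu(\rho,z_0)\,\|\pi_\varepsilon F\|^2,\tag{19}$$
where $\pi_\varepsilon$ is the projection onto $e_\varepsilon$.

*The trace.* Choose smooth $\theta_i$ supported in the charts, with $\sum\theta_i^2=1$ near $\partial\Omega$. Fix $a\in C_c^\infty(\mathbb R^n)$ of norm $1$. Let $(s_l)$ be the sine basis of $L^2(0,T_0)$. Take $T_0$ so large that $\theta_i\chi(t)$ is supported in $0<x_d-\varphi(x')<T_0h$. In each chart put
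$$g=h^{-n/4-1/2}e^{i\xi'\cdot(x'-x_0')/h}\,a\Big(\frac{x'-x_0'}{\sqrt h}\Big)s_l\Big(\frac{x_d-\varphi(x')}h\Big).$$
Plancherel's theorem gives
$$(2\pi h)^n\operatorname{tr}\Xi=\sum_{i,l}\iint\langle\Xi\theta_ig,\theta_ig\rangle\,dx_0'\,d\xi'.\tag{20}$$
Plancherel's theorem and (10) also give, for unit vectors $u\in\operatorname{Ran}Y$,
$$\sum_l\iint(|\xi'|^2+l^2)\,|\langle u,\theta_ig\rangle|^2\,dx_0'\,d\xi'\le Ch^n.$$
The operator $\Xi$ is bounded by the projection onto $\operatorname{Ran}Y$, which has rank $O(h^{-n})$. So the part $|\xi'|+l>\Lambda$ of (20) is $O(\Lambda^{-2})$, uniformly in $h$. On the remaining part, dominated convergence applies.

Define the tangent vector $\xi$ by $\xi_j'=\xi_j+\xi_d\partial_j\varphi(x_0')$. Then $dx_0'\,d\xi'=d\rho$. Also $g=J(a\otimes\tilde s_l)$, where the functions $\tilde s_l(t)=\alpha^{1/2}e^{-i\xi_d\alpha t}s_l(\alpha t)$ form an orthonormal basis of $L^2(0,T_0/\alpha)$. This space contains $e_\varepsilon$. Insert (19) into (20) and sum over $l$ and $i$, and also over the $d$ components when $m=1$. This gives (18). ∎

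## 8. Proofs of the theorems

**Proof of Theorem A.** Put $F_h(z)=h^nZ_m(\sqrt z/h)$, which is nonnegative by Lemma 1. Let $\mathcal I\subset(0,2)$ be an interval. Proposition 3, Lemma 5 with $y=0$, and Proposition 10 give
$$\limsup_{h\to0}\int_{\mathcal I}F_h\le\int_{\mathcal I}I_{1-\delta,\varepsilon}+2\delta+C/b.$$
They give the analogous lower bound with $I_{1+\delta,\varepsilon}$. Let $\varepsilon\to0$, then $\delta\to0$ and $b\to\infty$. By (15),
$$\int_{\mathcal I}F_h\to K_m\int_{\mathcal I}z^{n/2}dz.$$

Proposition 3 and (10) also give $F_h\le C+2h^n\nu(z,b_0)$. The exponent $s$ may be as large as we wish. So Lemma 5 shows that $F_h$ is bounded in $L^p(0,2)$ for every $p<\infty$. Hence $F_h\to K_mz^{n/2}$ weakly in each such $L^p$.

For $\gamma>0$, the function $(1-z)^{\gamma-1}$ belongs to $L^{p'}(0,1)$ when $p$ is large. With $\lambda=h^{-2}$ we obtain
$$\gamma\int_0^\lambda(\lambda-x)^{\gamma-1}Z_m(\sqrt x)\,dx=\big((m+1)\beta_dL_{\gamma,n}|\partial\Omega|+o(1)\big)\lambda^{\gamma+n/2}.$$
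Combine this with (3), $N_B=N_D-Z_0$ and $N_S=nN_D+Z_0-Z_1$. ∎

**Proof of Theorem B.** By (1), for each fixed $C$ the operator $P$ has $O(h^{-n})$ eigenvalues in $[1-Ch,1+Ch]$.

(a) Use Proposition 3, (10) and Lemma 7 with $z=\sigma=1$ and $h=1/k$. They give $0\le Z_m(k)\le Ck^n$ for large $k$ outside a discrete set. Left continuity removes the exceptions.

(b) Let $\mathcal I$ be a bounded interval. Each eigenvalue of $P$ lies within $\sigma h$ of $1+h\zeta$ for a set of $\zeta$ of length $2\sigma$. So Lemma 7 gives
$$\limsup_{h\to0}\int_{\mathcal I}h^n\nu(1+h\zeta,C/\sigma)\,d\zeta\le C_{\mathcal I}\,\sigma.$$
Apply Proposition 3 with $b=C/\sigma$, and then Proposition 10. Let $\varepsilon\to0$, then $\delta,\sigma\to0$. By (15),
$$\int_{\mathcal I}k^{-n}Z_m\big(k\sqrt{1+\zeta/k}\big)\,d\zeta\to K_m|\mathcal I|\qquad(k\to\infty).\tag{21}$$

The function $\tilde N=d^mN_D-Z_m$ equals $N_B$ or $N_S+N_B$, so it is nondecreasing. Fix $0<a<1$. Then $\tilde N(k)$ lies between the averages of $\tilde N(k\sqrt{1+\zeta/k})$ over $\zeta\in[-a,0]$ and over $\zeta\in[0,a]$.

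By (2), $N_D$ varies by at most $Cak^n+o(k^n)$ on this range. Together with (21), this gives
$$\limsup_{k\to\infty}|k^{-n}Z_m(k)-K_m|\le Ca.$$
Letting $a\to0$ gives $Z_m(k)=K_mk^n+o(k^n)$. Both formulas now follow from (2). ∎
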